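# Kröger's inequality on Riemannian manifolds with the Weyl constant and remainders of optimal order

Claude

*Autonomous unpublished manuscript*

**Abstract.** El Soufi, Harrell, Ilias and Stubbe bounded sums of Neumann eigenvalues on a manifold in terms of a constant defined through Nash embeddings. We replace it by the Weyl constant, with an error that depends only on a lower Ricci bound and the injectivity radius. For the Laplacian we obtain a curvature error and a favourable boundary term, both of optimal order, for every open set of finite volume. In $\mathbb R^n$ this improves the Kröger and Li–Yau inequalities by universal factors $1\mp c_nk^{-1/n}$.

## 1. Introduction

Let $(M,g)$ be a smooth Riemannian manifold without boundary, of dimension $n\ge2$. Let $\Omega\subset M$ be open with $0<|\Omega|<\infty$. Let $w>0$, $\rho$, $V$ be real functions such that $w,1/w,V,\rho,\nabla\rho$ are bounded on $\Omega$. Denote by $\mu_0\le\mu_1\le\cdots$ the min–max values on $H^1(\Omega)$ of
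$$
\frac{\int_\Omega(|\nabla f|^2+Vf^2)\,we^{-2\rho}}{\int_\Omega f^2e^{-2\rho}}.
$$
Write $\mu_j^N$ and $\mu_j^D$, $j\ge0$, for those of the Neumann and Dirichlet Laplacians. With $\omega_n$ the volume of the unit ball, put
$$
W=\frac{\omega_n}{(2\pi)^n},\qquad L=\frac{2W}{n+2},\qquad \Lambda_k=\Big(\frac{k}{W|\Omega|}\Big)^{2/n},
$$
$$
\bar w=\frac1{|\Omega|}\int_\Omega w,\qquad \bar V=\frac1{|\Omega|}\int_\Omega(V+|\nabla\rho|^2)w .
$$
Positive constants $c,C$ depend only on $n$ unless indicated. We write $a\simeq b$ for $ca\le b\le Ca$.

### Previous results

In $\mathbb R^n$, Kröger [18] and Berezin and Li–Yau [19] proved
$$
\frac1k\sum_{j<k}\mu_j^N\le\frac n{n+2}\Lambda_k\le\frac1k\sum_{j<k}\mu_j^D .
$$
For bounded domains in a general manifold, the main theorem of El Soufi–Harrell–Ilias–Stubbe [10, Theorem 3.1] states
$$
\frac1k\sum_{j<k}\mu_j\le (WH_\Omega)^{2/n}\,\frac n{n+2}\Lambda_k\,\bar w+\bar V, \tag{1}
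$$
together with the corresponding Riesz mean and heat trace bounds. The constant $H_\Omega$ is an infimum over isometric embeddings of $M$. We show in §6 that $WH_\Omega\ge q_n>1$ unless $M$ is an open subset of $\mathbb R^n$. Thus (1) never has the sharp leading term on a curved manifold.

Sharp leading terms are known on homogeneous spaces, by Strichartz [20] and [10]. See [5] for spheres and [7] for hyperbolic space. Under a lower Ricci bound alone, Colbois–Maerten [6] extended Buser's eigenvalue bound to domains, with a non-sharp constant.

In $\mathbb R^n$ there are several refinements.

- Harrell–Stubbe [15] added to Kröger's inequality a term of the correct order that involves the width of $\Omega$. See [14, 21] for other refinements.
- Frank–Larson [12] obtained perimeter corrections for convex sets.
- For arbitrary open sets of finite measure, Frank–Larson–Pfeiffer [13] improved the Riesz mean bounds at energy $z$ by the relative amount $c\exp(-C\sqrt z\,|\Omega|^{1/n})$.

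### New results

For $K\ge0$, consider the hypothesis
$$
M\text{ is complete},\qquad \operatorname{Ric}\ge-K,\qquad \operatorname{inj}(M)\ge K^{-1/2}. \tag{K}
$$
Every closed manifold satisfies (K) for some $K$. Every relatively compact open set has a neighbourhood isometric to an open subset of a closed manifold.

**Theorem 1.** (a) Under (K), for all $k\ge1$ and $z\ge\bar V$,
$$
\frac1k\sum_{j<k}\mu_j\le\frac n{n+2}\big(\sqrt{\Lambda_k}+C\sqrt K\big)^2\,\bar w+\bar V,
$$
$$
\sum_j(z-\mu_j)_+\ge L|\Omega|\,(z-\bar V)\Big(\sqrt{(z-\bar V)/\bar w}-C\sqrt K\Big)_+^n .
$$

(b) Let $\Omega$ be relatively compact in any $(M,g)$. There is $C_*=C_*(\Omega,g)$, independent of $w,\rho,V$, such that for all $k\ge1$, $z\in\mathbb R$ and $t>0$,
$$
\frac1k\sum_{j<k}\mu_j\le\Big(\frac n{n+2}\Lambda_k+C_*\Big)\bar w+\bar V,
$$
$$
\sum_j(z-\mu_j)_+\ge \frac{L|\Omega|}{\bar w^{n/2}}(z-\bar V-C_*\bar w)_+^{1+n/2},\qquad
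\sum_je^{-t\mu_j}\ge\frac{|\Omega|\,e^{-t(\bar V+C_*\bar w)}}{(4\pi t\bar w)^{n/2}} .
$$

For $M=\mathbb R^n$, part (a) is the Euclidean bound of [10]. On every other manifold satisfying (K), it is strictly stronger than (1) for all $k\ge CK^{n/2}|\Omega|$.

For the Laplacian we can take $C_*=CK$, and we also gain a boundary term. Define the perimeter at scale $h$ by
$$
\mathcal P_h=h^{-n-1}\,\big|\{(x,y)\in\Omega\times(M\setminus\Omega):d(x,y)<h\}\big| .
$$
For a bounded Lipschitz domain it is comparable to $|\partial\Omega|$ as $h\to0$.

**Theorem 2.** Assume (K). For all $z>0$ with $z\ge K$,
$$
\sum_j(z-\mu_j^N)_+\ge L|\Omega|z^{1+\frac n2}+c\,\mathcal P_{1/\sqrt z}\,z^{\frac{n+1}2}-CK|\Omega|z^{\frac n2}, \tag{2}
$$
$$
\sum_j(z-\mu_j^D)_+\le L|\Omega|z^{1+\frac n2}-c\,\mathcal P_{1/\sqrt z}\,z^{\frac{n+1}2}+CK|\Omega|z^{\frac n2}. \tag{3}
$$
Put $\Gamma_k=\sqrt{\Lambda_k}\,\mathcal P_{1/\sqrt{\Lambda_k}}/|\Omega|$ if $\Lambda_k\ge K$, and $\Gamma_k=0$ otherwise. Then for every $k\ge1$,
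$$
\frac1k\sum_{j<k}\mu_j^N\le\frac n{n+2}\Lambda_k-c\Gamma_k+CK,\qquad
\frac1k\sum_{j<k}\mu_j^D\ge\frac n{n+2}\Lambda_k+c\Gamma_k-CK . \tag{4}
$$

No regularity of $\partial\Omega$ and no upper curvature bound are assumed. Section 6 shows that the orders of both corrections are optimal, and that neither bound in (K) can be dropped. We do not compute $c$ or $C$.

**Corollary 3.** For every open $\Omega\subset\mathbb R^n$ of finite measure and every $k\ge1$,
$$
\frac1k\sum_{j<k}\mu_j^N\le\frac n{n+2}\Lambda_k\,(1-ck^{-1/n}),\qquad
\frac1k\sum_{j<k}\mu_j^D\ge\frac n{n+2}\Lambda_k\,(1+ck^{-1/n}).
$$

*Proof.* By Riesz's rearrangement inequality, balls minimise $\mathcal P_h$ at given volume. Hence $\mathcal P_h\ge c|\Omega|^{1-1/n}$ for $h\le(W|\Omega|)^{1/n}$. Apply (4) with $K=0$. ∎

To my knowledge, Theorems 1 and 2, Corollary 3 and the local Weyl law in Theorem 5 are new. That law supplies the test functions for Theorem 1. Its pointwise error is one order too large for Theorem 2. However, the error averages out away from $\partial\Omega$, and near $\partial\Omega$ it is absorbed by terms discarded in Kröger's argument.

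## 2. Geometric estimates

Except in §6 and the proof of Theorem 1(b), we assume (K). The case $K=0$ follows by letting $K\downarrow0$. By scaling we may take $K=1/100$, so that
$$
\operatorname{Ric}\ge-1,\qquad\operatorname{inj}(M)\ge10 .
$$
Let $H=-\Delta\ge0$ on $L^2(M)$, with heat kernel $p^M_t$. We use two known facts.

**(F1)** For $0<t\le1$, we have $p_t^M(x,x)\le C/|B(x,\sqrt t)|$ and $\|\nabla e^{-tH}f\|_\infty\le Ct^{-1/2}\|f\|_\infty$. These are the Li–Yau and Bakry–Émery estimates [2].

**(F2)** There is $r_0(n)>0$ such that each point is the origin of harmonic coordinates on $\{|y|<r_0\}$ in which $g_{ij}(0)=\delta_{ij}$, $\frac12\le(g_{ij})\le2$ and $\|\partial g\|_{L^{4n}}\le C$. This is due to Anderson–Cheeger [1]. In these coordinates $\|g\|_{C^{3/4}}\le C$ and $\Delta=g^{ij}\partial_i\partial_j$.

For a unit vector $v$, let $\gamma_v$ be its geodesic. Let $S(r,v)$ be the shape operator at $\gamma_v(r)$ of the sphere of radius $r$ about $\gamma_v(0)$, written in a parallel frame. Put
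$$
A=S-\frac Ir,\qquad m=\operatorname{tr}A,\qquad\kappa=|m'|+\frac{|m|}r,\qquad\beta=\int_0^r|A| .
$$

**Lemma 4.** For all $x\in M$ and $0<r\le1$:

1. $|m|\le C$, $\beta\le C\sqrt r$ and $\int_0^1\kappa\,dr\le C$, for every $v$.
2. $\int_{SB(x,1)}\kappa(r,v)\,dv\le C$, where $dv$ is Liouville measure on the unit tangent bundle.
3. $\int_{S_xM}\beta(r,v)^2\,dv\le Cr^{3/2}$.

Estimates like part 1 go back to Brocks [4] and Dai–Wei [8]. Part 2 uses averaging over the geodesic flow, as in the Berger–Green inequality.

*Proof.* The function $s=\operatorname{tr}S$ is smooth on $(0,10)$ and satisfies
$$
s'=-|S|^2-\operatorname{Ric}(\dot\gamma,\dot\gamma)\le1-\frac{s^2}{n-1}.
$$
Thus $|s|\le C$ on $[1,3]$, since otherwise $s$ would blow up, forwards or backwards, within time $1/2$. Set $q=|S|^2+|\operatorname{Ric}(\dot\gamma,\dot\gamma)|$. Then $q\le2-s'$, so
$$
\int_1^3q(r,v)\,dr\le C . \tag{5}
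$$

Let $\phi_t$ be the geodesic flow. For $b\in[1,2]$ put $U(r)=S(r+b,\phi_{-b}v)$, and solve $\mathcal J'=U\mathcal J$ with $\mathcal J(0)=I$. Then $\mathcal J$ is a Jacobi matrix along $\gamma_v$. The Jacobi matrix with initial data $(0,I)$ is $\mathcal J(r)\int_0^r(\mathcal J^T\mathcal J)^{-1}$. Hence
$$
S(r,v)=U(r)+\Big(\int_0^rE_tE_t^T\,dt\Big)^{-1},\qquad E_t=\mathcal J(r)\mathcal J(t)^{-1}.
$$
The singular values of $E_t$ lie between $\exp(\pm\int_0^r|U|)$, and $\int_0^1|U|^2\le C$ by (5). Therefore
$$
|A(r)|\le|U(r)|+\frac Cr\int_0^r|U| . \tag{6}
$$

Put $\sigma=|A|^2+\operatorname{Ric}(\dot\gamma,\dot\gamma)$. Hardy's inequality, (5) and (6) give $\int_0^1(|A|^2+|\sigma|)\le C$. The Riccati equation reads $(r^2m)'=-r^2\sigma$, so
$$
m=-r^{-2}\int_0^rt^2\sigma\,dt,\qquad\kappa\le|\sigma|+3r^{-3}\int_0^rt^2|\sigma|\,dt . \tag{7}
$$
This proves part 1.

By (6),
$$
|\sigma(r,v)|\le Cq(r+b,\phi_{-b}v)+\frac Cr\int_0^rq(t+b,\phi_{-b}v)\,dt .
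$$
Integrate over $b\in[1,2]$ and $v\in SB(x,1)$. Invariance of Liouville measure, (5) and Bishop's inequality give $\int_{SB(x,1)}|\sigma(r,v)|\,dv\le C|B(x,3)|\le C$. Now (7) gives part 2.

For part 3, let $u=d(x,\cdot)^2/2$, so that $\Delta u=n+rm$ and $|\nabla^2u-g|=r|A|$. In the coordinates (F2), $\tilde u=u-|y|^2/2$ satisfies $|\tilde u|\le C|y|^{11/4}$ and $|\Delta\tilde u|\le C|y|^{3/4}$ near $0$. For $r\le c$, the interior $W^{2,2}$ estimate gives
$$
\|\partial^2\tilde u\|_{L^2(B(x,r))}\le Cr^{n/2+3/4}.
$$
The Christoffel term in $\nabla^2u$ obeys the same bound by Hölder's inequality, and so does $g_{ij}-\delta_{ij}$. By part 1, the polar volume element is comparable to the Euclidean one. Thus $\int_{S_xM}\int_{r/2}^r|A|^2\le Cr^{1/2}$. Sum over dyadic scales and use $\beta^2\le r\int_0^r|A|^2$. For $r\ge c$, use part 1. ∎

In polar coordinates write $g=dr^2+r^2\mathfrak g$, and let $\theta=\sqrt{\det\mathfrak g}$, computed relative to the round metric. Then $\log\theta=\int_0^rm$, and the eigenvalues of $\mathfrak g$ lie in $[e^{-2\beta},e^{2\beta}]$. So for $r\le1$ we have $\theta\simeq1$, $|B(x,r)|\simeq r^n$, and
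$$
|\theta-1|\le C\!\int_0^r\!|m|,\qquad|\theta\mathfrak g^{-1}-I|\le C\beta,\qquad|\operatorname{tr}\mathfrak g^{-1}-(n-1)|\le2\!\int_0^r\!|m|+C\beta^2 . \tag{8}
$$

## 3. A local Weyl law under a lower Ricci bound

Let $\lambda\ge1$, $z=\lambda^2$, $h=1/\lambda$ and $P=\mathbf 1_{[0,z]}(H)$. The kernel of $P$ defines a smooth map $\Phi(x)=P(x,\cdot)\in L^2(M)$. Put
$$
N(x)=\|\Phi(x)\|^2,\qquad T(x)=\|d\Phi_x\|_{HS}^2,\qquad R(x)=(z-H)_+(x,x).
$$
By (F1), $N\le e\,p^M_{h^2}(x,x)\le C\lambda^n$. Since $\frac12\Delta N=T-\langle H\Phi,\Phi\rangle$, we have
$$
zN-T=R-\tfrac12\Delta N. \tag{9}
$$

**Theorem 5.** For every $x\in M$ and every unit vector $v$ at $x$,
$$
|N-W\lambda^n|\le C\lambda^{n-1},\qquad\Big|T-\frac{nW}{n+2}\lambda^{n+2}\Big|+|R-L\lambda^{n+2}|\le C\lambda^{n+1}, \tag{10}
$$
$$
\int_{B(x,1)}|R-L\lambda^{n+2}|\le C\lambda^n, \tag{11}
$$
$$
\Big|\,\|d\Phi_x(v)\|^2-\frac W{n+2}\lambda^{n+2}\Big|\le C\lambda^{n+3/2}. \tag{12}
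$$

For a fixed closed manifold, the estimate for $N$ is the Levitan–Avakumović–Hörmander theorem. Here the constants depend only on $n$. We use a variant of Pleijel's contour method.

*Proof.* Let $p_t(r)$ be the Euclidean heat kernel. Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. An estimate holds *on average* if it holds after integrating in $x$ over any unit ball.

**Step 1: approximate point sources.** Set $k_t(x,y)=(\chi p_t)(d(x,y))$ and $D=k_{h^2}-p^M_{h^2}$. The residual $\mathsf e_t=(\partial_t+H_y)k_t$ is supported in $r=d(x,y)<1$, and $|\mathsf e_t|\le|m||p_t'|+C$ for $t\le1$. Duhamel's formula gives
$$
D(x,\cdot)=\int_0^{h^2}e^{-(h^2-t)H}\mathsf e_t(x,\cdot)\,dt. \tag{13}
$$
By Lemma 4, $\int_{S_xM}|m|\,dv$ is $O(1)$, and $O(r)$ on average. So $\|\mathsf e_t(x,\cdot)\|_1$ is $O(t^{-1/2})$, and $O(1)$ on average. Let $\xi$ be normal coordinates at $x$. Using (8) and the $L^1$-contractivity of $e^{-tH}$, we find that
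$$
\varepsilon(x):=\|D(x,\cdot)\|_1+\int_{\mathbb R^n} p_{h^2}|\chi^2\theta-1|\,d\xi\quad\text{is }O(h),\text{ and }O(h^2)\text{ on average.} \tag{14}
$$

We also have $\sup_y\int|\mathsf e_t(x,y)|\,dx\le Ct^{-1/2}$. Integrate (13) against $\varphi(x)\in C_c(M)$ and apply (F1):
$$
\Big|\nabla_y\int\varphi(x)D(x,y)\,dx\Big|\le C\|\varphi\|_\infty\int_0^{h^2}\frac{dt}{\sqrt{t(h^2-t)}}\le C\|\varphi\|_\infty .
$$
By duality and the symmetry of $D$, this gives $\|\nabla_xD(x,\cdot)\|_1\le C$.

Fix $x$ and write $p=p_{h^2}$ and $Y_i=\xi_i/r$. For $1\le i\le n$ define
$$
f_0=\chi p,\quad f_i=\partial_{\xi_i}f_0=f_0'Y_i,\qquad\tilde f_0=p^M_{h^2}(x,\cdot),\quad\tilde f_i=-\partial_{x_i}p^M_{h^2}(x,\cdot).
$$
Since $f_i=-\partial_{x_i}k_{h^2}(x,\cdot)$, we have
$$
\|f_0\|_1\le C,\quad\|f_0-\tilde f_0\|_1\le\varepsilon,\qquad\|f_i\|_1\le C\lambda,\quad\|f_i-\tilde f_i\|_1\le C . \tag{15}
$$

**Step 2: a resolvent identity.** Let $\zeta=ze^{2\mathrm i\alpha}$ with $0<\alpha<\pi$, and put $\eta=\lambda\sin\alpha$. For $t\ge0$,
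$$
|\zeta-z|=2\lambda\eta,\qquad|t-\zeta|\ge\lambda\eta,\qquad\frac{t+z}{|t-\zeta|}\le\frac{C\lambda}\eta . \tag{16}
$$
Write $(\cdot,\cdot)$ for the bilinear $L^2(M)$ pairing, and set $G_i=(f_i,(H-\zeta)^{-1}f_i)$. Let $G_i^0$ be the same quantity for the Euclidean Laplacian $\Delta_0$, with sources $p$ and $\partial_ip$.

Let $u=(-\Delta_0-\zeta)^{-1}p$, a radial function. For $\lambda=1$, the Hankel function formula bounds the resolvent kernel by $Cr^{-(n-1)/2}e^{-\eta r}$ for $r\ge1$, and by a fixed integrable function for $r\le1$. Convolving with derivatives of the Gaussian and rescaling, we get for $j\le2$
$$
|\partial^ju|\le C\lambda^jE,\qquad E:=\lambda^{n-2}(1+\lambda r)^{-\frac{n-1}2}e^{-\eta r},\qquad E^2r^{n-1}\le\lambda^{n-3}e^{-2\eta r}. \tag{17}
$$

Put $u_0=\chi u$ and $u_i=u_0'Y_i$. Since $u_0'(0)=0$, we have $|u_0'|\le C\lambda\min(1,\lambda r)E$. The cutoff error $\psi=-2\chi'u'-u\Delta_0\chi$ is supported in $\frac12\le r<1$, and $|\partial^j\psi|\le C\lambda^{j+1}E$ for $j\le1$.

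On $M$, the residuals $e_i=(H-\zeta)u_i-f_i$ are
$$
e_0=\psi-mu_0',\qquad e_i=\partial_i\psi-mu_0''Y_i+u_0'Z_i,\qquad Z_i:=-\Delta Y_i-\frac{n-1}{r^2}Y_i .
$$
Symmetry of the resolvent gives
$$
G_i=(f_i,u_i)-(u_i,e_i)+(e_i,(H-\zeta)^{-1}e_i). \tag{18}
$$
Below, $\iint$ means $\int_{S_xM}\int_0^1dr\,dv$.

**Step 3: the case $i=0$.** By (14) and (17),
$$
|(f_0,u_0)-G_0^0|\le C\lambda^{n-2}\varepsilon,\qquad|(u_0,\psi)|\le C\lambda^{n-2}e^{-\eta}.
$$
Since $|(m\theta r^{n-1})'|\le C\kappa r^{n-1}$, integration by parts gives
$$
|(u_0,mu_0')|=\tfrac12\Big|\iint(m\theta r^{n-1})'u_0^2\Big|\le C\lambda^{n-3}\iint\kappa e^{-2\eta r}. \tag{19}
$$
The last term of (18) has modulus at most
$$
\frac{\|e_0\|^2}{\lambda\eta}\le\frac{C\lambda^{n-2}}\eta\Big(e^{-\eta}+\iint m^2e^{-2\eta r}\Big).
$$
Apply Lemma 4, using $m^2\le Cr\kappa$ for the averaged bound. We obtain
$$
|G_0-G_0^0|\le C\mathcal E,\qquad\mathcal E:=\lambda^{n-3}+\frac{\lambda^{n-2}}{\eta(1+\eta)^{1/2}}, \tag{20}
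$$
$$
\eta\,|G_0-G_0^0|\le C\lambda^{n-3}+\frac{C\lambda^{n-2}}{(1+\eta)^2}\qquad\text{on average.} \tag{21}
$$

**Step 4: the case $i\ge1$.** Since $|\theta-1|\le Cr$, we have $|(f_i,u_i)-G_i^0|\le C\lambda^{n-1}$. Also $|(u_i,\partial_i\psi)|\le C\lambda^ne^{-\eta}$. The argument of (19), with $u_0'$ in place of $u_0$, gives $|(u_i,mu_0''Y_i)|\le C\lambda^{n-1}$.

Integration by parts on geodesic spheres gives
$$
(u_0'Z_i,\varphi)=\iint u_0'\,\big[\mathfrak g^{-1}(dY_i,d_v\varphi)-(n-1)Y_i\varphi\big]\,\theta\,r^{n-3}. \tag{22}
$$
The right side vanishes if $\mathfrak g$ and $\theta$ are replaced by $I$ and $1$, because $Y_i$ is a first spherical harmonic.

Take $\varphi=u_i$. By (8) and $\beta\le C\sqrt r$,
$$
|(u_i,u_0'Z_i)|\le C\lambda^{n-1}\int_0^1\min(1,\lambda r)^2r^{-3/2}\,dr\le C\lambda^{n-1/2}.
$$
Summing over $i$ gives more, because $\sum_i\mathfrak g^{-1}(dY_i,dY_i)=\operatorname{tr}\mathfrak g^{-1}$. By (8) and parts 1 and 3 of Lemma 4,
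$$
\Big|\sum_i(u_i,u_0'Z_i)\Big|\le C\lambda^{n-1}\iint\Big(\frac{|m|}r+\frac{\beta^2}{r^2}\Big)\le C\lambda^{n-1}.
$$

For general $\varphi$, (8), (22) and $|u_0'|/r\le C\lambda^2E$ give
$$
|(e_i,\varphi)|\le C\lambda\,\|E(1+\beta/r)\|_{L^2(B(x,1))}\,\big(\|\nabla\varphi\|+\lambda\|\varphi\|\big).
$$
Part 3 of Lemma 4 therefore yields
$$
\|(H+z)^{-1/2}e_i\|^2\le C\lambda^{n-1}\int_0^1r^{-1/2}e^{-2\eta r}\,dr\le\frac{C\lambda^{n-1}}{(1+\eta)^{1/2}}.
$$
By (16), the last term of (18) is at most $C\lambda/\eta$ times this. Altogether,
$$
\Big|\sum_{i=1}^n(G_i-G_i^0)\Big|\le C\lambda^2\mathcal E,\qquad|G_i-G_i^0|\le C\lambda^{5/2}\mathcal E . \tag{23}
$$

**Step 5: contour integration.** Let $\nu_i$ be $e^{2h^2t}$ times the spectral measure of $\tilde f_i$. These positive measures do not depend on $h$. They satisfy $\nu_0([0,z])=N(x)$ and $\nu_i([0,z])=\|\partial_i\Phi(x)\|^2$. Let $\nu_i^0$ be their Euclidean counterparts, so that
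$$
\nu_0^0([0,z])=W\lambda^n,\qquad\nu_i^0([0,z])=\frac{W\lambda^{n+2}}{n+2}.
$$

Let $b$ be holomorphic near $\{|\zeta|\le z\}$, with $b(z)=0$. For $t\ge0$,
$$
b(t)e^{2h^2t}\mathbf 1_{[0,z]}(t)=\frac1{2\pi \mathrm i}\oint_{|\zeta|=z}\frac{b(\zeta)e^{2h^2\zeta}}{\zeta-t}\,d\zeta .
$$
The integrand is bounded uniformly in $t$, by (16). The kernel of $b(H)e^{2h^2H}P$ is bounded by $C\lambda^n\sup|b|$. So (15) lets us replace $\tilde f_i$ by $f_i$, and
$$
\int_{[0,z]}b\,d(\nu_i-\nu_i^0)=-\frac1{2\pi \mathrm i}\oint b\,e^{2h^2\zeta}(G_i-G_i^0)\,d\zeta+O(\lambda^n\varepsilon_i\sup|b|), \tag{24}
$$
where $\varepsilon_0=\varepsilon$ and $\varepsilon_i=\lambda$ for $i\ge1$. Note that $|d\zeta|=2\lambda^2d\alpha$, and that $\int_0^\pi(1+\eta)^{-a}d\alpha\le C/\lambda$ for $a\ge3/2$.

First take $b=z-\zeta$, so that $|b|=2\lambda\eta$ on the circle. Then (20) gives the bound for $R$ in (10), and (21) gives (11).

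Next put $s=\lambda/(z+\lambda-\zeta)$ and take
$$
b_-=1-s^2,\qquad b_+=1+s^2-2s^3.
$$
These functions have the following properties.

- They are bounded on the disc, and $|b_\pm|\le C\min(1,\eta)$ on the circle.
- On $[0,z]$, $b_-\le1$ and $b_+\ge\mathbf 1_{[0,z-\lambda]}$.
- $\int_0^z|b_\pm-1|\,dt\le C\lambda$.

Moreover $\lambda^2\int_0^\pi\min(1,\eta)\,\mathcal E\,d\alpha\le C\lambda^{n-1}$. Hence (20) and (24) give
$$
\nu_0([0,z])\ge W\lambda^n-C\lambda^{n-1},\qquad\nu_0([0,z-\lambda])\le W\lambda^n+C\lambda^{n-1}.
$$
These hold for all $\lambda\ge1$, which proves the bound for $N$. The same argument with (23) proves the bound for $T$ and (12). ∎

## 4. Proof of Theorem 1

We use the averaged variational principle of Harrell–Stubbe, as in [10], with test functions normalised to have constant density.

**Lemma 6.** Let $\Psi(x)=B(x,\cdot)$ be a smooth map $M\to L^2(M)$, where $B$ is a real self-adjoint operator with $\|B\|\le1$. Suppose that $\|\Psi\|^2\ge Ws^n>0$ and $\|d\Psi\|_{HS}^2\le\tau\|\Psi\|^2$ on $\Omega$. Then for all $z\in\mathbb R$,
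$$
\sum_j(z-\mu_j)_+\ge W|\Omega|s^n(z-\tau\bar w-\bar V). \tag{25}
$$

*Proof.* Put $a=(Ws^n)^{1/2}/\|\Psi\|\le1$ and $\Xi=a\Psi$. Then $\|\Xi\|^2=Ws^n$, and $d\Xi$ is the component of $a\,d\Psi$ orthogonal to $\Xi$. Hence $\|d\Xi\|_{HS}^2\le\tau Ws^n$.

Let $F_i$ be the components of $e^\rho\Xi$ in a real orthonormal basis of $L^2(M)$. In the Hilbert space $L^2(\Omega,e^{-2\rho})$ they satisfy
$$
\sum_i|\langle F_i,f\rangle|^2=\|B(\mathbf 1_\Omega ae^{-\rho}f)\|_{L^2(M)}^2\le\|f\|^2 .
$$
Let $Q$ be the weighted quadratic form and $\mathcal H$ its operator. It follows that
$$
\sum_j(z-\mu_j)_+=\operatorname{Tr}(z-\mathcal H)_+\ge\sum_i\langle F_i,(z-\mathcal H)_+F_i\rangle\ge\sum_i\big(z\|F_i\|^2-Q(F_i)\big).
$$
Since $\langle\Xi,d\Xi\rangle=0$, we have $e^{-2\rho}\sum_i|\nabla F_i|^2\le Ws^n(\tau+|\nabla\rho|^2)$. This gives (25). ∎

Taking $s=\sqrt{\Lambda_k}$ and $z=\mu_{k-1}$ in (25) gives
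$$
\frac1k\sum_{j<k}\mu_j\le\tau\bar w+\bar V. \tag{26}
$$

**Part (a).** Given $s>0$, take $\Psi=\Phi$ with $\lambda=s+C'$, where $C'$ is a large dimensional constant. By (10), Lemma 6 applies with $\tau=\frac n{n+2}(s+C)^2$. The first claim is (26). For the second, choose $s$ in (25) so that $(s+C)^2\bar w=z-\bar V$. If no such $s>0$ exists, the claim is trivial.

**Part (b).** We may assume that $M$ is closed. In this part, constants may depend on $(M,g)$. Hadamard's parametrix [17, §§17.4–17.5] gives, for $|t|<t_0$ and $J$ large,
$$
\cos(t\sqrt H)(x,x)=\sum_{j=0}^Ja_j(x)E_j(t)+r_J(t,x).
$$
Here the $a_j$ are smooth, $a_0=1$, and $r_J\in C^4$. Each $E_j$ is an even distribution, homogeneous of degree $2j-n$, and $E_0$ is the Euclidean kernel.

Choose an even Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and $\operatorname{supp}\hat\varphi\subset(-t_0,t_0)$. Put $F=\mathbf 1_{[-\lambda,\lambda]}*\varphi$, so that $0\le F\le1$, and let $B=F(\sqrt H)^{1/2}$.

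The $j$th term contributes $\frac{a_j(x)}{2\pi}\int_{-\lambda}^\lambda\hat E_j*\varphi$ to $\|\Psi(x)\|^2=F(\sqrt H)(x,x)$.

- For $j=0$ this is $W\lambda^n+O(\lambda^{n-2})$, because $\varphi$ is even.
- For $j\ge1$ it is $O(\lambda^{n-2})$, because $\hat E_j$ is even and homogeneous of degree $n-1-2j$. In the borderline case $n=2$, $j=1$, this forces $\hat E_j$ to be a multiple of $\delta_0$.
- The remainder contributes $\pi^{-1}\int r_J(t,x)\hat\varphi(t)\,t^{-1}\sin(\lambda t)\,dt$, which is bounded in $C^2(M)$.

Thus $\|\Psi\|^2=W\lambda^n+O(\lambda^{n-2})$ in $C^2(M)$. Applying $-\partial_t^2$ to the expansion gives in the same way
$$
\langle H\Psi,\Psi\rangle=\frac{nW}{n+2}\lambda^{n+2}+O(\lambda^n).
$$
Since $\|d\Psi\|_{HS}^2=\langle H\Psi,\Psi\rangle+\frac12\Delta\|\Psi\|^2$, Lemma 6 applies with $\lambda^2=s^2+C'$, $C'$ large, and $\tau=\frac n{n+2}s^2+C_*$.

The first claim is (26). The second follows by optimising (25) in $s$. The third follows from the second and $e^{-t\mu}=t^2\int_{\mathbb R} e^{-tz}(z-\mu)_+\,dz$. ∎

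## 5. Proof of Theorem 2

Bishop's inequality gives $\mathcal P_s\le C|\Omega|/s$ for $s\le10$. By (F1) and domain monotonicity, the Dirichlet heat trace at time $1$ is at most $C|\Omega|$. So the Dirichlet spectrum is discrete, and (2) and (3) hold in any bounded range $K\le z\le z_0(n)$ after enlarging $C$. We may therefore assume that $\lambda=1/h=\sqrt z$ exceeds a large dimensional constant.

### 5.1. Balanced balls

Fix a small $\epsilon_0(n)>0$. Call a ball $B$ *balanced* if $\epsilon_0<|B\cap\Omega|/|B|<1-\epsilon_0$.

**Lemma 7.** (a) If $s\le s'\le1$, then $c\,\mathcal P_{s'}\le\mathcal P_s\le(s'/s)^{n+1}\mathcal P_{s'}$.

(b) For $s\le1$ there are finitely many balanced balls $B_\alpha=B(x_\alpha,r_\alpha)$ with $r_\alpha\le s$, such that the balls $B(x_\alpha,4r_\alpha)$ are disjoint and $\sum r_\alpha^n\ge cs\mathcal P_s$.

*Proof.* (a) The second inequality is immediate from the definition. For the first, put
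$$
I(t)=\int_{SM}|\mathbf 1_\Omega(\gamma_v(t))-\mathbf 1_\Omega(\gamma_v(0))|\,dv .
$$
Invariance of Liouville measure makes $I$ even and subadditive. Since $\theta\simeq1$,
$$
\mathcal P_s\simeq s^{-n-1}\int_0^sI(t)t^{n-1}\,dt.
$$
For $0<t\le s/2$, average $I(t)\le I(t')+I(t+t')$ over $t'\in(s/4,s/2)$. This gives $I(t)\le Cs\mathcal P_s$. By subadditivity, $I(t)\le C(t+s)\mathcal P_s$ for all $t>0$, and (a) follows.

(b) Let $\mathcal C$ be the open set of centres of balanced balls of radius at most $s$. By Lebesgue's density theorem and continuity in the radius, for almost every $x\notin\mathcal C$ the density of $\Omega$ in $B(x,r)$ is within $\epsilon_0$ of $\mathbf 1_\Omega(x)$ for all $r\le s$.

Suppose $x\in\Omega$ and $y\notin\Omega$ are two such points with $d(x,y)<s/2$. Then $(1-\epsilon_0)|B(x,s/2)|\le\epsilon_0|B(y,s)|$, which is impossible for small $\epsilon_0$. So almost every pair counted by $\mathcal P_{s/2}$ has a point in $\mathcal C$. Hence $|\mathcal C|\ge cs\mathcal P_{s/2}\ge cs\mathcal P_s$. Apply Vitali's covering lemma to the fourfold dilates of the balanced balls, and pass to a finite subfamily. ∎

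We use these balls with $s=\delta h$, where $\delta=\delta(n)$ is small and chosen below. Thus
$$
r_\alpha\le\delta h,\qquad\sum_\alpha r_\alpha^n\ge c\delta h\mathcal P_h. \tag{27}
$$

The remainder identities (28) and (31) below are classical; see [13]. The new step is to bound the sum of the two remainders in each identity from below by the perimeter.

### 5.2. The Neumann gain

**Lemma 8.** $\displaystyle\sum_j(z-\mu_j^N)_+\ge\int_\Omega(zN-T)+c\lambda^{n+1}\mathcal P_h$.

*Proof.* We may assume that the left side is finite. Write $-\Delta_\Omega^N-z=\mathcal L_+-\mathcal L_-$ for the decomposition into positive and negative parts. Then $\mathcal L_+\le-\Delta^N_\Omega$ and $\mathcal L_-\le z$. Let $J:L^2(M)\to L^2(\Omega)$ be restriction, and put
$$
X=\mathcal L_+^{1/2}JP,\qquad Y=\mathcal L_-^{1/2}J(1-P).
$$
Summing the quadratic form over an orthonormal basis of $\operatorname{Ran}P$ gives
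$$
\int_\Omega(zN-T)=\|\mathcal L_-^{1/2}JP\|_{HS}^2-\|X\|_{HS}^2.
$$
Since $JJ^*=1$, it follows that
$$
\operatorname{Tr}\mathcal L_-=\int_\Omega(zN-T)+\mathcal S,\qquad\mathcal S:=\|X\|_{HS}^2+\|Y\|_{HS}^2 . \tag{28}
$$

*Test functions.* Use the coordinates (F2) at $x_\alpha$. The coordinate ball $D_\alpha=\{|y|<2r_\alpha\}$ lies between $B_\alpha$ and $B(x_\alpha,4r_\alpha)$. So the Lebesgue density $a$ of $\Omega$ in $D_\alpha$ satisfies $a(1-a)\ge c$.

By Bogovskii's theorem [3], every mean-zero $f\in L^2(D_\alpha)$ is the Euclidean divergence of some $\mathbf b\in H_0^1(D_\alpha)^n$ with $\|\partial\mathbf b\|_2\le C\|f\|_2$. Take $f=\mathbf 1_\Omega-a$. Then $\int_\Omega\operatorname{div}\mathbf b\,dy\ge cr_\alpha^n$. Normalising a suitable component of $\mathbf b$ gives $\varphi_\alpha\in H_0^1(D_\alpha)$ with
$$
\|\nabla\varphi_\alpha\|_2=1,\qquad\|\varphi_\alpha\|_2\le Cr_\alpha,\qquad\Big|\int_\Omega\partial\varphi_\alpha\,dy\Big|\ge cr_\alpha^{n/2}. \tag{29}
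$$
Define $\Theta_\alpha=\int_\Omega d\Phi(\nabla\varphi_\alpha)\in L^2(M)$.

*Lower bound for $\Theta_\alpha$.* If $\|f\|_2=1$, then $|Pf|\le C\lambda^{n/2}$ and $|\Delta Pf|\le C\lambda^{2+n/2}$. Apply the interior $W^{2,4n}$ estimate at scale $h$ and Morrey's inequality, and take the supremum over $f$. Together with (F2), this gives
$$
\big\|\sqrt{\det g}\,g^{ij}\partial_i\Phi(y)-\partial_j\Phi(0)\big\|\le C\delta^{3/4}\lambda^{1+n/2}\qquad(y\in D_\alpha).
$$
By (12) and (29),
$$
\|\Theta_\alpha\|\ge(c-C\delta^{3/4})\,\lambda^{1+n/2}r_\alpha^{n/2}. \tag{30}
$$

*Comparison with $\mathcal S$.* Evaluate the form of $-\Delta^N_\Omega-z$ on the pair $(JPf,J\varphi_\alpha)$, for arbitrary $f\in L^2(M)$. This gives
$$
\Theta_\alpha=\underbrace{X^*\mathcal L_+^{1/2}J\varphi_\alpha-PJ^*\mathcal L_-^{1/2}Y\varphi_\alpha}_{=:\Theta_\alpha'}\;-\;PJ^*\mathcal L_-JP\varphi_\alpha+zP(\mathbf 1_\Omega\varphi_\alpha).
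$$
Since $\|Pf\|_2\le C\lambda^{n/2}\|f\|_1$, the last two terms have norm at most
$$
C\lambda^{2+n/2}r_\alpha^{1+n/2}\le C\delta\lambda^{1+n/2}r_\alpha^{n/2}.
$$
For small $\delta$, (30) therefore gives $\|\Theta_\alpha'\|^2\ge c\lambda^{n+2}r_\alpha^n$.

The $\varphi_\alpha$ have disjoint supports. Hence the maps
$$
(t_\alpha)\mapsto\mathcal L_+^{1/2}J\sum t_\alpha\varphi_\alpha,\qquad(t_\alpha)\mapsto\lambda\sum t_\alpha\varphi_\alpha
$$
have norm at most $C$ from $\ell^2$ to $L^2$. It follows that $\sum_\alpha\|\Theta_\alpha'\|^2\le C\mathcal S$. Now (27) gives $\mathcal S\ge c\lambda^{n+1}\mathcal P_h$. ∎

### 5.3. The Dirichlet gain

**Lemma 9.** $\displaystyle\sum_j(z-\mu_j^D)_+\le\int_\Omega R-c\lambda^{n+1}\mathcal P_h$.

*Proof.* Extend the Dirichlet eigenfunctions by zero. Let $\Pi$ be the projection in $L^2(M)$ onto those with eigenvalue below $z$. Expanding in the Dirichlet eigenbasis gives
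$$
\mathcal S':=\int_\Omega R-\sum_j(z-\mu_j^D)_+=\|(z-H)_+^{1/2}(\mathbf 1_\Omega-\Pi)\|_{HS}^2+\|(H-z)_+^{1/2}\Pi\|_{HS}^2 . \tag{31}
$$
Put $P_1=\mathbf 1_{[0,z/2]}(H)$ and $P_2=\mathbf 1_{[0,2z]}(H)$. Then
$$
\|P_1\mathbf 1_\Omega(1-P_2)\|_{HS}\le\|P_1(\mathbf 1_\Omega-\Pi)\|_{HS}+\|\Pi(1-P_2)\|_{HS}\le C\sqrt{\mathcal S'/z}.
$$

Let $a_\alpha$ be the density of $\Omega$ in $B_\alpha$, and put $\varphi_\alpha=r_\alpha^{-n/2}(\mathbf 1_\Omega-a_\alpha)\mathbf 1_{B_\alpha}$. These functions are orthogonal, with
$$
\|\varphi_\alpha\|_2\le C,\qquad\int_M\varphi_\alpha=0,\qquad\int_\Omega\varphi_\alpha\ge cr_\alpha^{n/2}.
$$
By (10), each map $x\mapsto P_i(x,\cdot)$ has norm comparable to $\lambda^{n/2}$ and oscillates by at most $C\delta\lambda^{n/2}$ on $B_\alpha$. Therefore
$$
\|P_1\mathbf 1_\Omega\varphi_\alpha\|\ge(c-C\delta)(\lambda r_\alpha)^{n/2},\qquad\|P_2\varphi_\alpha\|\le C\delta(\lambda r_\alpha)^{n/2}.
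$$
For small $\delta$ we get $\|P_1\mathbf 1_\Omega(1-P_2)\varphi_\alpha\|^2\ge c(\lambda r_\alpha)^n$. Summing over $\alpha$ and using (27) gives $\mathcal S'\ge c\lambda^{n+1}\mathcal P_h$. ∎

### 5.4. Averaging the error

Let $F$ be either $R-L\lambda^{n+2}$ or $zN-T-L\lambda^{n+2}$. By (10), $|F|\le C\lambda^{n+1}$. For $h\le\ell\le1$ put
$$
\psi_y(x)=\frac{\chi(d(x,y)/\ell)}{\int_M\chi(d(x,y')/\ell)\,dy'},\qquad\phi(x)=\int_\Omega\psi_y(x)\,dy .
$$
The denominator is comparable to $\ell^n$. Since $\Delta r=(n-1)/r+m$ and $|m|\le C$, we have $|\psi_y|+|\Delta\psi_y|\le C_\ell$.

Use (9) and (11), integrate the term $\Delta N$ by parts twice, and recall that $N\le C\lambda^n$. This gives
$$
\Big|\int_M\psi_yF\Big|\le C_\ell\lambda^n .
$$
Since $\int_M\psi_y(x)\,dy=1$, Lemma 7(a) gives $\|\mathbf 1_\Omega-\phi\|_1\le C\ell\mathcal P_\ell\le C\ell\mathcal P_h$. Consequently
$$
\Big|\int_\Omega F\Big|\le C\ell\,\lambda^{n+1}\mathcal P_h+C_\ell\,\lambda^n|\Omega| .
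$$
Choose $\ell=\ell(n)$ so small that the first term is at most half the gain in Lemmas 8 and 9. This proves (2) and (3).

### 5.5. Eigenvalue sums

If $\Lambda_k\ge K$, the Dirichlet bound in (4) follows from (3) and $\sum_{j<k}\mu_j^D\ge kz-\sum_j(z-\mu_j^D)_+$ at $z=\Lambda_k$. Otherwise it is trivial.

For the Neumann bound, (2) implies, for some $C_1\ge1$ and all $z$,
$$
\sum_j(z-\mu_j^N)_+\ge L|\Omega|(z-C_1K)_+^{1+n/2}.
$$
Take $z=\mu^N_{k-1}$ and $t=(z-C_1K)/\Lambda_k$. Then
$$
\frac1k\sum_{j<k}\mu_j^N=z-\frac1k\sum_j(z-\mu_j^N)_+\le C_1K+\Lambda_k\Big(t-\frac2{n+2}t_+^{1+n/2}\Big).
$$
The bracket is concave, with strict maximum $n/(n+2)$ at $t=1$. It remains to gain $c\Gamma_k$. Note that $\Gamma_k\le C\Lambda_k$.

- If $\Lambda_k\le2$, then $\Gamma_k$ is absorbed into $CK$.
- If $t\notin[\frac12,2]$, the bracket gains $c\Lambda_k\ge c'\Gamma_k$.
- Otherwise $z\ge1$ and $z\simeq\Lambda_k$. Keeping the perimeter term of (2) and using Lemma 7(a) gains $c\Gamma_k$.

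This completes the proof of Theorem 2. ∎

## 6. Comparison and sharpness

**The constant in (1) is not sharp.** By its definition in [10],
$$
H_\Omega=\inf_{d,F}\Big(\frac{n+2}{d+2}\Big)^{n/2}\frac{C_F}{\omega_d}.
$$
Here $F:M\to\mathbb R^d$ ranges over isometric embeddings, and $C_F$ satisfies
$$
r^{n-d}\int_{|p|<r}\Big|\int_\Omega ue^{\mathrm ip\cdot F}\Big|^2dp\le C_F\|u\|^2\qquad(r>0,\ u\in L^2(\Omega)).
$$
For $u\in C_c^\infty(\Omega)$, the left side tends to $(2\pi)^n\omega_{d-n}\|u\|^2$ as $r\to\infty$, by the Agmon–Hörmander formula [16, §7.1]. Hence $WH_\Omega$ is at least the infimum, over admissible $d$, of
$$
q(d)=\Big(\frac{n+2}{d+2}\Big)^{n/2}\frac{\Gamma(\frac d2+1)}{\Gamma(\frac n2+1)\,\Gamma(\frac{d-n}2+1)} .
$$
We have $q(n)=1$, and $q$ is strictly increasing because $(\log\Gamma)''(t)>1/t$. Unless $M$ is isometric to an open subset of $\mathbb R^n$, we must have $d\ge n+1$. Then $WH_\Omega\ge q_n:=q(n+1)>1$. For surfaces, $q_2=6/5$.

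**The leading constant and the order of the boundary term are optimal.** For bounded Lipschitz $\Omega\subset\mathbb R^n$, Frank–Larson [11] proved
$$
\sum_j(z-\mu_j^{N/D})_+=L|\Omega|z^{1+n/2}\pm\big(c_n|\partial\Omega|+o(1)\big)z^{(n+1)/2},\qquad c_n>0.
$$
So the leading constant, the order of the perimeter term and the exponent in Corollary 3 cannot be improved. For non-constant $w$ we keep the factor $\bar w$ from [10] and do not claim asymptotic equality.

**The additive constant cannot be replaced by $o(1)$.** Let $\Omega=M$ be a closed hyperbolic manifold, and suppose that $\frac1k\sum_{j<k}\mu_j^N\le\frac n{n+2}\Lambda_k+o(1)$. Then
$$
\sum_j(z-\mu_j^N)_+\ge L|M|z^{1+n/2}-o(z^{n/2}),
$$
so the heat trace is at least $(4\pi t)^{-n/2}|M|(1-o(t))$. This contradicts the expansion $(4\pi t)^{-n/2}|M|\,(1-n(n-1)t/6+O(t^2))$.

**The injectivity radius cannot be dropped from (2).** On a flat torus put $D(z)=\sum_j(z-\mu_j^N)_+-L|M|z^{1+n/2}$. By Poisson summation, $\int_0^\infty e^{-tz}D(z)\,dz\to0$ as $t\to0$. Since $D$ is positive for small $z>0$, it is negative somewhere, although $\operatorname{Ric}=0$.

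**The Ricci bound cannot be dropped from (2).** Take a tower of normal covers of a closed hyperbolic manifold with injectivity radius tending to infinity. Along it, $|M|^{-1}\sum_j(z-\mu_j^N)_+\to0$ for $0<z<(n-1)^2/4$, by [9]. So (2) fails with $K=\operatorname{inj}(M)^{-2}$.
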